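\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amscd,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\lra}{\longrightarrow}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
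\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\satdeg}{sat.deg}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title{Linear regularity bounds for singular schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Our aim is to show that the regularity of an arbitrary homogeneous ideal is bounded linearly in the degrees of its generators, with a coefficient that depends only on the number of variables and on the local structure of the projective scheme that it defines.

Let $k$ be an algebraically closed field of any characteristic, and let $S=k[x_0,\ldots,x_r]$ with $r\ge 1$. Fix a non-zero proper homogeneous ideal
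\[ J\ \subseteq\ S \qquad\text{generated in degrees } \le d, \]
and write $X\subseteq\PP^r$ for the corresponding subscheme. The regularity $\reg(J)$ is the least integer $t$ such that for every $i$ the $i^{\text{th}}$ syzygies of $J$ are generated in degrees $\le t+i$. It is the larger of two numbers: the Castelnuovo--Mumford regularity of the ideal sheaf $\II_X$, and the saturation degree $\satdeg(J)$, the degree from which on $J$ agrees with its saturation. By \cite{BS}, it also bounds the degrees in a reverse lexicographic Gr\"obner basis of $J$ in general coordinates.

Two very different kinds of behavior are known. If $X$ is empty, then $\reg(J)\le (r+1)d-r$ by a theorem of Macaulay. If $X$ is a smooth complex variety, then Bertram, Ein and Lazarsfeld \cite{BEL} bounded $\reg(\II_X)$ linearly in $d$, and Ein, H\`a and Lazarsfeld \cite{EHL} proved that Macaulay's inequality holds for $J$ itself. For unrestricted $J$ one has $\reg(J)\le (2d)^{2^{r-1}}$ \cite{CS}, and the ideals of Mayr and Meyer \cite{MM} show that the exponent has to grow exponentially with $r$. This contrast is a main theme of the survey of Bayer and Mumford \cite{BM}. One would like to know which feature of $X$ accounts for it.

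A variant of an example of Caviglia \cite{Caviglia} suggests an answer. For $2\le\mu\le d$ put
\begin{equation}\label{Cav}
J\ =\ \big(x^\mu,\ y^\mu,\ xz^{d-1}-yw^{d-1}\big)\ \subseteq\ k[x,y,z,w].
\end{equation}
Then $X$ is a line with a structure of multiplicity $\mu$, and $\satdeg(J)\ge \mu d-1$ (Example \ref{CavEx}). Caviglia's quadratic growth is the case $\mu=d$. Here one of the two factors of $d$ comes from the equations, and the other is visible in the local rings of $X$.

We will see that this is what happens in general. For schemes that are not Cohen--Macaulay, the multiplicity has to be corrected to take embedded components into account. Given a closed point $x\in X$, choose a general flag of linear spaces $\PP^r=\Lambda_0\supset\Lambda_1\supset\ldots\supset\Lambda_r=\{x\}$, and set
\begin{equation}\label{DefMu}
\mu_x(X)\ =\ \max_{0\le i\le r}\ \length\, H^0_{\fm_x}\big(\OO_{X\cap\Lambda_i,\,x}\big).
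\end{equation}
Thus one measures the isolated or embedded point at $x$ of each general linear section through $x$. This is an elementary relative of the extended degrees of Doering, Gunston and Vasconcelos \cite{DGV}. Let $\mu(X)$ be the maximum of the $\mu_x(X)$, with $\mu(\varnothing)=1$.

Our main result makes no assumption on $X$ or on the characteristic.

\begin{theoremalpha}\label{ThmA}
If $J\subseteq S$ is generated in degrees $\le d$, then
\[ \mu(X)^{1/r}\ \le\ \reg(J)\ \le\ \big(\mu(X)+1\big)^{4(r+1)^3}\cdot d. \]
\end{theoremalpha}

\noindent The first inequality is elementary. The second says that regularity and saturation degree grow linearly with $d$ as long as the singularities stay bounded, of whatever kind they may be. Taken together, they show that $\reg(J)$ is determined, up to a power that is polynomial in $r$, by the degrees of the minimal generators of $J$ and by one local invariant. In particular, doubly exponential behavior of Mayr--Meyer type must already be present at a single point of $X$.

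The invariant $\mu_x$ is easy to compare with more familiar ones, and this gives:

\begin{corollaryalpha}\label{CorB}
Let $J\subseteq S$ be generated in degrees $\le d$.
\begin{enumerate}
\item[(i)] If $X$ is locally Cohen--Macaulay and has multiplicity $\le\mu$ at every point, then $\reg(J)\le(\mu+1)^{4(r+1)^3}\cdot d$.
\item[(ii)] If the graded rings $\gr_{\fm_x}\OO_{X,x}$ of all the tangent cones of $X$ have regularity $\le\lambda$, then $\reg(J)\le(\lambda+2)^{4(r+1)^4}\cdot d$.
\end{enumerate}
\end{corollaryalpha}

\noindent As far as we know, (i) is new already for $\mu=2$. By B\'ezout's theorem one may always take $\mu=d^r$ in (i), so that $\reg(J)\le(2d)^{4(r+1)^4}$ whenever $X$ is locally Cohen--Macaulay. The ideals \eqref{Cav} show that the coefficient of $d$ has to grow at least linearly with $\mu$. We have not tried to optimize the exponent $4(r+1)^3$, and we do not know its best value.

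Earlier linear bounds require the singularities to be mild, or else to be confined to a set of very small dimension. Chardin and Ulrich \cite{CU} treated local complete intersections with rational singularities, and de Fernex--Ein \cite{dFE} and Niu \cite{Niu} worked with log canonical hypotheses. Chardin \cite{Chardin} bounded $\reg(\II_X)$ linearly, in any characteristic, when $X$ is smooth away from a finite set. Where these results or those of \cite{BEL}, \cite{EHL} apply, their constants are far better than ours. For general singularities, Fall \cite{Fall} obtained a bound that is doubly exponential in the dimension of the singular locus.

As in \cite{CU} and \cite{Chardin}, one can disregard a small set of points, at the price of giving up the lowest local cohomology modules. Write $\fm=(x_0,\ldots,x_r)$.

\begin{theoremalpha}\label{ThmC}
Let $0\le c\le r$ and $\mu\ge 1$. Assume that $\mu_x(X)\le\mu$ for all $x\in X$ outside a closed set of dimension $<c$. Then
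\[ H^i_\fm(S/J)_t\ =\ 0\qquad\text{for } \ i\ge c\ \text{ and }\ t+i\ \ge\ (\mu+1)^{4(r+1)^3}\cdot d. \]
\end{theoremalpha}

\noindent For $c=0$ this is the upper bound in Theorem \ref{ThmA}. For $c=1$ it says that the same bound holds for $\reg(\II_X)$ even if $X$ is allowed finitely many completely arbitrary singular points.

Ein, H\`a and Lazarsfeld also proved that $\reg(J^a)\le(a+r)d-r$ for all $a$ when $X$ is a smooth complex variety. (For the asymptotic behavior of $\satdeg(J^a)$ in general, see \cite{HNT}.) A bound of the same shape holds for all local complete intersections, reduced or not.

\begin{corollaryalpha}\label{CorD}
There is a constant $C=C(r,\mu)$ such that if $X$ is a local complete intersection of multiplicity $\le\mu$ at every point, then
\[ \reg(J^a)\ \le\ (a+C)\,d\qquad\text{for every } a\ge1. \]
\end{corollaryalpha}

The idea of the proof is to study the minimal free resolution $F$ of $S/J$, whose degrees are unknown, by restricting it to every subvariety $Z\subseteq\PP^r$. Suppose that on a birational model of each $Z$ the homology of $F$ agrees with a sum of line bundles of small degree, up to an error that is killed by a form of small degree. In characteristic $p$, a d\'evissage for Frobenius pull-backs then bounds the regularity. Neither the degree nor the singularities of $Z$ enter the estimate, because they contribute only constants that disappear in the limit. This step uses the viewpoint of Arapura's Frobenius amplitude \cite{Arapura} and the splitting argument of Mehta and Ramanathan \cite{MR}. The strategy of passing from annihilators to vanishing appears in \cite{Chardin}.

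On a normal model, the required information can be tested along arcs. We show that the homology of $F$ along an arc can be recovered, with a controlled denominator, from Taylor expansions of the generators of $J$ to an order that depends only on $r$ and $\mu(X)$. This is a uniform version, for families, of an Artin--Rees property of $\Tor$ that goes back to Levin \cite{Levin}. The Taylor coefficients are forms of degree $\le d$, and they fill matrices with a bounded number of rows. Cramer's rule therefore supplies all the forms that we need, in degrees that are linear in $d$.

The vanishing criterion is established in \S\ref{S1}. In \S\ref{S2} we discuss the invariant $\mu_x$ and prove the local results about Koszul homology. These are combined in \S\ref{S3} to prove the statements above.

\numberwithin{equation}{section}

\section{Frobenius and vanishing}\label{S1}

In this section $k$ has characteristic $p>0$. By a \emph{complex} we mean a bounded complex of vector bundles in homological degrees $\ge0$. We write $\OO(e)[j]$ for the line bundle $\OO(e)$ placed in homological degree $j$, so that its $i^{\text{th}}$ hypercohomology group is $H^{i+j}(\OO(e))$. If $q$ is a power of $p$, then $\cC^{(q)}$ denotes the pull-back of a complex $\cC$ under the corresponding power of the absolute Frobenius.

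Let $Z\subseteq\PP^r$ be a subvariety, by which we mean a reduced and irreducible closed subscheme. A \emph{form on} $Z$ is a non-zero homogeneous element of its coordinate ring. A \emph{model} of $Z$ is a variety $Z'$ with a projective birational morphism $\pi:Z'\to Z$. We use the same notation for $\OO(1)$ and for its pull-back to $Z'$.

\begin{definition}
Let $D$ be a positive integer. A complex $\cG$ on a model of $Z$ is \emph{$D$-positive} if there is a form $f$ on $Z$, of degree $\delta\le D$, such that $f:\cG\to\cG(\delta)$ is homotopic to a map that factors through a finite direct sum of complexes $\OO(e)[j]$ with $e\ge-D$ and $j\ge0$. The sum is allowed to be zero.
\end{definition}

\begin{theorem}\label{Criterion}
Let $\cC$ be a complex on $\PP^r$. Assume that every subvariety of positive dimension has a model on which the pull-back of $\cC$ admits a filtration with at most $\ell$ successive quotients, each of them a $D$-positive complex. Then
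\[ \HH^i\big(\PP^r,\cC(t)\big)\ =\ 0\qquad\text{for }\ i>0\ \text{ and }\ t>(r\ell+1)D. \]
\end{theorem}

\begin{proof}
Call a coherent sheaf $\cF$ on $\PP^r$ \emph{$s$-good} if there is a constant $b\ge 0$, depending on $\cF$ but not on $q$, such that
\[ \HH^i\big(\cC^{(q)}\otimes\cF(t)\big)=0\qquad\text{for all } i>0,\ \text{all } q,\ \text{and all } t\ge(s\ell+1)Dq+b. \]
Twists and extensions of $s$-good sheaves are $s$-good. We claim that every sheaf whose support has dimension $\le s$ is $s$-good. This is clear for $s=0$, and we argue by induction.

Any such sheaf has a finite filtration whose quotients are twists of structure sheaves of subvarieties. So it is enough to treat $\OO_Z$, where $Z$ has dimension $s$. Let $\pi:Z'\to Z$ be a model as in the hypothesis. By Serre vanishing there is a line bundle $L$ on $Z'$ with
\[ R^i\pi_*L=0\quad\text{and}\quad H^i\big(Z',L(t)\big)=0\qquad\text{for } i>0,\ t\ge0. \]
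The sheaf $\cA=\pi_*L$ is torsion-free of rank one on $Z$, so a twist of $\cA$ embeds in $\OO_Z$ with cokernel of dimension $<s$. It therefore suffices to prove that $\cA$ is $s$-good.

Let $\cG$ be one of the quotients of the given filtration, and let $g$ be the form attached to it. Frobenius pull-back preserves homotopies. Hence, up to homotopy, multiplication by $g^q$ on $\cG^{(q)}$ factors through a sum of complexes $\OO(qe)[j]$ with $e\ge -D$ and $j\ge0$. It follows that $g^q$ annihilates $\HH^i\big(Z',\cG^{(q)}\otimes L(t)\big)$ for $i>0$ and $t\ge Dq$. Let $f$ be the product of the forms attached to all the quotients, and put $\delta=\deg f\le\ell D$. Exact sequences of vector bundles remain exact after pull-back, so using the projection formula we find that
\begin{equation}\label{ZeroMap}
f^q:\ \HH^i\big(\cC^{(q)}\otimes\cA(t-q\delta)\big)\lra\HH^i\big(\cC^{(q)}\otimes\cA(t)\big)
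\end{equation}
is zero for $i>0$ and $t-q\delta\ge Dq$.

On the other hand, $\cA/f^q\cA$ has a filtration with quotients $(\cA/f\cA)(-j\delta)$ for $0\le j<q$. The sheaf $\cA/f\cA$ does not depend on $q$, and by induction it is $(s-1)$-good, say with constant $b$. Consequently
\[ \HH^i\big(\cC^{(q)}\otimes(\cA/f^q\cA)(t)\big)=0\qquad\text{for } i>0,\ t\ge(s\ell+1)Dq+b. \]
In this range \eqref{ZeroMap} is both surjective and zero. So $\cA$ is $s$-good, and the claim is proved.

In particular $\OO_{\PP^r}$ is $r$-good. If $i>0$ and $t>(r\ell+1)D$, then $\HH^i(\cC^{(q)}(qt))=0$ for $q\gg0$. Since $\PP^r$ is Frobenius split, $\HH^i(\cC(t))$ is a direct summand of this group.
\end{proof}

\section{Local preliminaries}\label{S2}

The characteristic is again arbitrary. We first record some properties of $\mu_x$. We then show that it controls how far one must go in a Taylor expansion in order to compute Koszul homology, first at a point and then along an arc.

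Recall that elements $z_1,\ldots,z_n$ of the maximal ideal of a local ring are \emph{filter-regular} on a finitely generated module $W$ if, for $0\le i<n$, the kernel of $z_{i+1}$ on $W/(z_1,\ldots,z_i)W$ has finite length. Equivalently, for each $i$ the sequence $z_1,\ldots,z_i$ is regular on $W_\fp$ for every non-maximal prime $\fp$ in the support of $W$ that contains it. This property is preserved when the $z_i$ are replaced by powers.

\subsection{The invariant $\mu_x$}

The following Lemma justifies the definition \eqref{DefMu}. It will also allow us to reduce modulo $p$.

\begin{lemma}\label{Constructible}
In a family of subschemes of $\PP^r$ over a noetherian base, the lengths appearing in \eqref{DefMu} are constructible functions of the point and the flag. In particular, $\mu_x$ is well defined and is a constructible function on the total space. Moreover, general linear coordinates centered at a given point $x$ are filter-regular on $\OO_{X,x}$.
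\end{lemma}

\begin{proof}
Let $M$ be a finitely generated module over $B[z_1,\ldots,z_r]$, where $B$ is a noetherian domain. Then $M'=H^0_{(z)}(M)$ is finite over $B$, and multiplication by the $z_i$ embeds $M/M'$ in $(M/M')^{r}$. By generic flatness, after inverting a non-zero element of $B$ the module $M'$ is free, and both $M'\subseteq M$ and this embedding remain injective on all fibres. The fibre of $M'$ is then $H^0_{(z)}$ of the fibre of $M$. Noetherian induction gives the first assertion, and the second follows by taking generic values along the fibres of the flag bundle. The same reasoning, applied to the kernels of the $z_i$, shows that filter-regularity is a constructible condition on the coordinates. It holds on a dense set by prime avoidance.
\end{proof}

\begin{proposition}\label{Compare}
Let $x\in X$ be a closed point.
\begin{enumerate}
\item[(i)] If $\OO_{X,x}$ is Cohen--Macaulay, then $\mu_x(X)$ is its multiplicity.
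\item[(ii)] If $\gr_{\fm_x}\OO_{X,x}$ has regularity $\le\lambda$, then $\mu_x(X)\le(\lambda+1)^r$.
\item[(iii)] If $\II_X$ is $\lambda$-regular, then $\mu_x(X)\le\lambda^r$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $z_1,\ldots,z_r$ be general linear coordinates at $x$. Write $W=\OO_{X,x}$ and $W'=W/(z_1,\ldots,z_i)$.

(i) The ring $W'$ has positive depth for $i<\dim W$. For $i=\dim W$ its length is the multiplicity of $W$, and for larger $i$ the length can only drop.

(ii) Put $G=\gr W$ and $G'=G/(z_1,\ldots,z_i)$. The $z_j$ are filter-regular on $G$, so $\reg G'\le\lambda$. They form a superficial sequence in $W$, so the surjection $G'\to\gr W'$ has a kernel of finite length. The initial forms of the elements of $H^0_{\fm_x}(W')$ span a submodule of $\gr W'$ of the same length. That length is therefore at most the length of $H^0_{G_+}(G')$. The latter module lives in degrees $\le\lambda$, so its length is at most $\binom{\lambda+r}{r}\le(\lambda+1)^r$.

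(iii) A general hyperplane $H$ through $x$ contains no associated point of $X$ except possibly $x$. So the $\lambda$-regular sheaf $\II_X\otimes\OO_H$ maps onto $\II_{X\cap H/H}$ with a kernel of finite length. By induction each $Y=X\cap\Lambda_i$ is $\lambda$-regular in $\Lambda_i$. Hence
\[ \length H^0_{\fm_x}(\OO_{Y,x})\ \le\ h^0\big(\OO_Y(\lambda-1)\big)\ \le\ \tbinom{\lambda-1+r}{r}\ \le\ \lambda^r.\qedhere \]
\end{proof}

Statement (iii) gives the lower bound in Theorem \ref{ThmA}. Statements (i) and (ii) reduce Corollary \ref{CorB} to the upper bound.

\subsection{Koszul homology and finite jets}

For the rest of this section fix integers $n\ge2$ and $\mu\ge1$, and put
\[ m=\mu+1,\qquad N=m^n. \]
Given elements $z=(z_1,\ldots,z_n)$ of a ring and a module $W$, we write $\Kos(W)$ for the Koszul complex of $z$ on $W$, and $H(W)=\bigoplus H_j(W)$ for its homology. Multiplication by each $z_i$ is null-homotopic on $\Kos(W)$.

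In this subsection $(R,\fm)$ is a regular local ring with regular system of parameters $z_1,\ldots,z_n$.

\begin{definition}
A finitely generated $R$-module $W$ is \emph{$\mu$-bounded} if $z$ is filter-regular on $W$ and
$\length H^0_\fm\big(W/(z_1,\ldots,z_i)W\big)\le\mu$ for $0\le i<n$.
\end{definition}

Given an integer $b\ge1$, set
\begin{equation}\label{Exponents}
a_i=b\mu m^{i-1}+1,\qquad W_i=W/(z_1^{a_1},\ldots,z_i^{a_i})W.
\end{equation}
Since $1+\sum_{j\le i}(a_j-1)\le bm^i$, we have
\begin{equation}\label{Containment}
(z_1,\ldots,z_i)^{bm^i}\ \subseteq\ (z_1^{a_1},\ldots,z_i^{a_i}).
\end{equation}

\begin{lemma}\label{Powers}
If $W$ is $\mu$-bounded and $0\le i<n$, then $H^0_\fm(W_i)$ has length at most $\mu a_1\cdots a_i$, and it is killed by $z_{i+1}^{a_{i+1}-1}$.
\end{lemma}

\begin{proof}
Put $\fq=(z_1,\ldots,z_i)$. The $\fq$-adic filtration of $R/(z_1^{a_1},\ldots,z_i^{a_i})$ has at most $bm^i$ non-zero quotients. They are free over $R/\fq$, of ranks $s_j$ with $\sum s_j=a_1\cdots a_i$. The resulting surjections
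\[ (W/\fq W)^{s_j}\lra\fq^jW_i/\fq^{j+1}W_i \]
are isomorphisms away from the closed point, by filter-regularity. Their kernels thus have finite length, so they remain surjective after applying $H^0_\fm$. Hence $H^0_\fm$ of the $j^{\text{th}}$ quotient has length $\le\mu s_j$ and is killed by $\fm^\mu$. By left exactness, $H^0_\fm(W_i)$ has length $\le \mu a_1\cdots a_i$ and is killed by $\fm^{\mu bm^i}=\fm^{a_{i+1}-1}$.
\end{proof}

\begin{lemma}\label{Image}
If $W$ is $\mu$-bounded, then $H(W)$ and $H(W/\fm^{N^2}W)$ have the same image in $H(W/\fm^NW)$.
\end{lemma}

\begin{proof}
Take $b=N$ in \eqref{Exponents}. Then $a_i-1\ge N$ for all $i$, and by \eqref{Containment} there are surjections
\[ W\lra W/\fm^{N^2}W\lra W_n\lra W/\fm^NW. \]
So it suffices to show that $H(W_i)$ and $H(W_{i+1})$ have the same image in $H(W/\fm^NW)$.

Write $y=z_{i+1}$ and $a=a_{i+1}$. The $y$-power torsion of $W_i$ is $H^0_\fm(W_i)$, and it is killed by $y^{a-1}$. Hence $y:y^{a-1}W_i\to y^aW_i$ is bijective. Since $y$ kills Koszul homology, the inclusion $y^aW_i\subseteq y^{a-1}W_i$ induces the zero map on $H$. Comparing connecting homomorphisms, we see that the image of $H(W_i/y^aW_i)$ in $H(W_i/y^{a-1}W_i)$ lies in the image of $H(W_i)$. The assertion follows, because $W_i/y^{a-1}W_i$ maps onto $W/\fm^NW$.
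\end{proof}

\subsection{An Artin--Rees theorem along arcs}

Now let
\[ V=k[[u]],\qquad R=V[[z_1,\ldots,z_n]],\qquad \fn=(z_1,\ldots,z_n)R. \]
We view an $R$-module as a family of modules over $k[[z]]$. Its Koszul homology need not inject into that of any truncation, as the example $R/(z_1-u)$ shows. The next result bounds this failure in terms of the torsion of one fixed truncation. From here on, $a_1,\ldots,a_n$ are the exponents \eqref{Exponents} with $b=1$.

\begin{proposition}\label{ArtinRees}
Let $\cW$ be a finitely generated $R$-module such that $u$ is a non-zerodivisor on $\cW$ and $\cW/u\cW$ is $\mu$-bounded. Suppose that $w\in V$ kills the $V$-torsion of $\cW/(z_1^{a_1},\ldots,z_n^{a_n})\cW$. Let
\[ \alpha:H(\cW)\lra H(\cW/\fn^N\cW) \]
be the natural map. Then there is a $V$-linear map $\theta$ in the opposite direction, preserving homological degree, such that $\theta\circ\alpha$ is multiplication by $w^{m^{n^3}}$.
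\end{proposition}

\begin{proof}
Put $\cW_i=\cW/(z_1^{a_1},\ldots,z_i^{a_i})\cW$, and let $T_i\subseteq\cW_i$ be the largest $R$-submodule that is finitely generated over $V$. Thus $T_n=\cW_n$.

\emph{Step 1.} We claim that for $i<n$, both $u$ and $z_{i+1}$ are non-zerodivisors on $\cW_i/T_i$. By completeness, a finitely generated $R$-module is finite over $V$ if and only if it vanishes at every non-maximal prime $\fp$ containing $u$. Let $\fp$ be such a prime in the support of $\cW_i$. Then $u,z_1,\ldots,z_i$ is a regular sequence on $\cW_\fp$, and one may append $z_{i+1}$ if it lies in $\fp$. Regular sequences in a local ring may be permuted and raised to powers. So $u$ and $z_{i+1}$ act injectively on $(\cW_i)_\fp=(\cW_i/T_i)_\fp$. Their kernels on $\cW_i/T_i$ are therefore finite over $V$, and hence zero by the maximality of $T_i$.

The claim gives injections
\begin{equation}\label{TwoInjections}
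T_i/uT_i\ \hookrightarrow\ H^0_{\fn}(\cW_i/u\cW_i),\qquad\quad T_i/z_{i+1}^{a_{i+1}}T_i\ \hookrightarrow\ T_{i+1}.
\end{equation}
By the first of these and Lemma \ref{Powers}, the module $T_i$ is generated over $V$ by $\nu_i=\mu a_1\cdots a_i$ elements. Since $V$ is a discrete valuation ring, so is every submodule of $T_i$.

\emph{Step 2.} The ring $R_\fn$ is regular, with regular system of parameters $z$. The module $(T_i)_\fn$ has length at most the rank of $T_i$ over $V$. By Step 1 it is the $z_{i+1}$-power torsion of $(\cW_i)_\fn$, and it coincides with $H^0_\fn((\cW_i)_\fn)$. All of this remains true if the exponents $a_j$ are replaced by $1$, in which case $T_i$ has at most $\mu$ generators. We conclude that $\cW_\fn$ is a $\mu$-bounded $R_\fn$-module. Lemma \ref{Powers}, applied to $\cW_\fn$, now yields
\begin{equation}\label{IntoKernel}
z_{i+1}^{a_{i+1}-1}\,T_i\ \subseteq\ T_i',\qquad\text{where }\ T_i'=\ker\big(T_i\to(T_i)_\fn\big).
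\end{equation}

\emph{Step 3.} By descending induction on $i$ we find $g_i\in R$ such that
\[ g_iT_i'=0\qquad\text{and}\qquad g_i\equiv w^{\nu_i\cdots\nu_{n-1}}\pmod{\fn}. \]
The ideal $\fn$ acts nilpotently on $\cW_n$, so $T'_n$ is the $V$-torsion of $\cW_n$ and we take $g_n=w$. Suppose that $g_{i+1}$ has been found. The second injection in \eqref{TwoInjections} carries the image of $T_i'$ into $T'_{i+1}$. Together with \eqref{IntoKernel} this gives
\[ g_{i+1}T_i'\ \subseteq\ z_{i+1}^{a_{i+1}}T_i\ \subseteq\ z_{i+1}T_i'. \]
Since $T_i'$ is generated by $\nu_i$ elements, the determinant trick produces an annihilator $g_i$ of $T_i'$ that is congruent to $g_{i+1}^{\nu_i}$ modulo $z_{i+1}$.

\emph{Step 4.} Fix $i<n$, and write $y=z_{i+1}$ and $a=a_{i+1}$. The kernel of $y^a$ on $\cW_i$ lies in $T_i$, which is killed by $g_iy^{a-1}$. So the formula $\phi(y^av)=g_iy^{a-1}v$ defines a homomorphism, and the square
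\[
\begin{CD}
y^a\cW_i @>{\subseteq}>> \cW_i\\
@V{\phi}VV @VV{g_i}V\\
\cW_i @>{y}>> \cW_i
\end{CD}
\]
commutes. Apply $\Kos$ and take mapping cones of the rows. The upper cone is quasi-isomorphic to $\Kos(\cW_{i+1})$. The lower cone retracts onto its subcomplex $\Kos(\cW_i)$, because $y$ is null-homotopic. We obtain a map $H(\cW_{i+1})\to H(\cW_i)$ whose composition with the natural map $H(\cW_i)\to H(\cW_{i+1})$ is multiplication by $g_i$. As $\fn$ kills Koszul homology, this is multiplication by $w^{\nu_i\cdots\nu_{n-1}}$.

By \eqref{Containment} there is a natural map $H(\cW/\fn^N\cW)\to H(\cW_n)$. Following it by the maps just constructed gives $\theta$ with $\theta\circ\alpha=w^E$, where $E=\sum_{i<n}\nu_i\cdots\nu_{n-1}$. Finally, $a_j\le m^j$, so $\nu_i\le m^{1+n(n-1)/2}\le m^{n^2/2}$ and $E\le n\,m^{n^3/2}\le m^{n^3}$. It remains only to multiply $\theta$ by a power of $w$.
\end{proof}

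\section{Proof of Theorems \ref{ThmA} and \ref{ThmC}}\label{S3}

We return to the ideal $J\subseteq S$. Let $F$ be the minimal graded free resolution of $S/J$. Put
\[ n=r+1,\qquad m=\mu+1,\qquad N=m^n,\qquad \rho=m^{3n^2}. \]
Note that $\rho^2\le m^{3n^3}$.

\subsection{The resolution along arcs}

Write $x=(x_0,\ldots,x_r)$, and let $z$ be a vector of $n$ new variables of degree one. For an $S$-algebra $B$ define
\[ M_B\ =\ B[z]\,\big/\,\big(g(x+z):g\in J\big),\qquad M_B^{s}\ =\ M_B/(z)^sM_B. \]
If $S$ acts on $B[z]$ through $x\mapsto x+z$, then $B[z]\cong S\otimes_kB$, and $\Kos(B[z])$ is a flat resolution of $B$ over $S$. Therefore $M_B\cong(S/J)\otimes_kB$, and
\[ H_j(M_B)\ =\ \Tor^S_j(S/J,B)\ =\ H_j(F\otimes B). \]
In this way we obtain maps
\[ \alpha_B:\ H_j(F\otimes B)\lra H_j(M_B^N). \]
They are natural in $B$, and homogeneous when $B$ is graded. The target of $\alpha_B$ is computed from finitely many Taylor coefficients of the generators of $J$.

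Fix a subvariety $Z\subseteq\PP^r$ such that $\mu_x(X)\le\mu$ for all $x\in X\cap Z$. Let $A$ be its homogeneous coordinate ring, and $K$ the fraction field of $A$. An \emph{arc} is a homomorphism of $k$-algebras $\gamma:A\to V=k[[u]]$ whose closed point $\gamma(0)$ is not the vertex of the cone over $Z$. We say that a statement holds for \emph{almost all} arcs if there is a form $h$ on $Z$ such that it holds whenever $\gamma(h)\ne0$ in $V$. This restricts only the generic point of the arc, and we will never need to know the degree of $h$.

We use two simple observations. First, the torsion of the cokernel of a matrix of rank $s$ over $V$ is killed by every $s\times s$ minor. (Minors of size zero are equal to $1$.) Second,
\begin{equation}\label{Cone}
\parbox{0.8\textwidth}{at any closed point of $\Spec A$ other than the vertex, the localization of $S/J$ and its completion are $\mu$-bounded with respect to general linear coordinates centered at that point.}
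\end{equation}
Indeed, the hyperplane $z_1=0$ misses the vertex, so it is an affine chart of $\PP^r$. Near this hyperplane $\Spec S/J$ is the product of an open subset of $X$ with a punctured line. So $z_1$ is a non-zerodivisor, and the remaining coordinates cut out the sections that appear in \eqref{DefMu}.

\begin{lemma}\label{Retraction}
There is a form $f_0$ on $Z$, of degree $\le m^{2n^3}d$, with the following property. For every $j$ and every arc with $\gamma(f_0)\ne0$, there is a $V$-linear map $\theta:H_j(M_V^N)\to H_j(F\otimes V)$ such that $\theta\circ\alpha_V=\gamma(f_0)$.
\end{lemma}

\begin{proof}
For $Q\in\mathrm{GL}_n(k)$, the $A$-module
\[ A[z]\,\big/\,\big(z_1^{a_1},\ldots,z_n^{a_n},\ g(x+Qz):g\in J\big) \]
is presented by a homogeneous matrix $\Psi(Q)$ with $a_1\cdots a_n\le m^{n^2}$ rows. Its entries are Taylor coefficients of generators of $J$. They have degree $\le d$ and depend polynomially on $Q$. Choose $Q_0$ for which the rank $s$ of $\Psi(Q_0)$ is maximal, and an $s\times s$ minor $\Delta(Q)$ with $\Delta(Q_0)\ne0$. Let $f_0$ be the $m^{n^3}$-th power of $\Delta(Q_0)$. Its degree is at most $m^{n^3+n^2}d$.

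Consider an arc for which $w=\gamma(\Delta(Q_0))$ is non-zero, and choose $Q$ general with respect to this arc. The order of $\gamma(\Delta(Q))$ is then at most that of $w$. Hence $\gamma(\Psi(Q))$ has rank exactly $s$, and $w$ kills the torsion of its cokernel.

Let $\cW$ be the completion of $M_V$ at $(u,z)$. It has the same Koszul homology and the same truncations as $M_V$, and $u$ is a non-zerodivisor on it. Moreover $\cW/u\cW$ is the completion of $S/J$ at $\gamma(0)$, which by \eqref{Cone} is $\mu$-bounded in the coordinates $Q^{-1}z$. Proposition \ref{ArtinRees} applies in these coordinates, and its conclusion is not affected by a linear change of $z$.
\end{proof}

We can now compare the homology of $F$ with a free module of small degree.

\begin{proposition}\label{Approximation}
Fix $j\ge0$. There exist a graded free module $G=\bigoplus_{i=1}^\beta A(e_i)$ with $\beta\le\rho$ and $|e_i|\le\rho d$, a form $f$ on $Z$ of degree $\le5m^{3n^3}d$, and maps
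\[ \tau_B:\ H_j(F\otimes B)\lra G\otimes_AB, \]
natural in the $A$-algebra $B$ and homogeneous when $B$ is graded, such that:
\begin{enumerate}
\item[(i)] $\tau_K$ is an isomorphism;
\item[(ii)] for almost all arcs, $f$ kills the kernel and the cokernel of $\tau_V$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the two maps
\[ H_j(F\otimes B)\ \overset{\alpha_B}{\lra}\ H_j(M^N_B)\ \longleftarrow\ H_j(M_B^{N^2}). \]
By generic flatness there is a form $h$, divisible by $f_0$, such that for $B=A_h$ these three modules are projective and commute with base change, and such that the two maps and their sum have constant rank. At a closed point of $\Spec A_h$ the two images coincide, by \eqref{Cone} and Lemma \ref{Image}. At such a point $\alpha$ is also injective, by Lemma \ref{Retraction} applied to the constant arc. Therefore
\begin{equation}\label{GenericImage}
\parbox{0.8\textwidth}{for every $A_h$-algebra $B$, the map $\alpha_B$ identifies $H_j(F\otimes B)$ with the image of $H_j(M_B^{N^2})$.}
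\end{equation}

Next we find cycles and cocycles of small degree. For $s=N$ or $s=N^2$, the $i^{\text{th}}$ term of $\Kos(M^s_A)$ is the quotient of
\[ P_i\ =\ \Lambda^i\big(A(-1)^n\big)\otimes_A A[z]/(z)^s \]
by the image of a homogeneous matrix $\phi_i$ whose entries have degree $\le d$. The free $A$-module $P_i$ has rank at most $2^nN^{2n}\le\rho$, and its generators lie in degrees between $0$ and $\rho$. The Koszul differentials $\partial_i:P_i\to P_{i-1}$ have constant entries. Thus the matrices $(\partial_{i+1},\phi_i)$ with target $P_i$ have at most $\rho$ rows, and their minors have degree $\le\rho d$. By Cramer's rule, the kernels of these matrices and of their transposes are spanned over $K$ by homogeneous vectors whose entries are such minors, up to sign. This has two consequences.
\begin{itemize}
\item The space $H_j(M_K^{N^2})$ is spanned by homogeneous cycles of $\Kos(M_A^{N^2})$ of degree at most $2\rho d$.
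\item The dual of $H_j(M_K^N)$ is spanned by homogeneous cocycles $\Kos_j(M_A^N)\to A(e)$ with $|e|\le\rho d$.
\end{itemize}

Put $\beta=\dim_KH_j(F\otimes K)$. By \eqref{GenericImage} we have $\beta\le\rho$, and we can choose $\beta$ such cycles, with images $v_1,\ldots,v_\beta$ in $\Kos_j(M^N_A)$, and $\beta$ such cocycles $\sigma_1,\ldots,\sigma_\beta$, in such a way that
\[ f_1\ =\ \det\big(\sigma_i(v_l)\big)\ \ne\ 0. \]
Here $\deg f_1\le3\rho^2d$. Let $G$ be the sum of the targets of the $\sigma_i$, write $\sigma=(\sigma_1,\ldots,\sigma_\beta)$, and define $\tau_B=\sigma\circ\alpha_B$. By \eqref{GenericImage}, the map $\tau_B$ is bijective whenever $B$ is a field in which $hf_1\ne0$. In particular (i) holds.

Let $f_2$ be a non-zero minor of maximal size of the matrix $(\partial_{j+1},\phi_j)$ for $s=N$, and set $f=f_0f_1f_2$. Then
\[ \deg f\ \le\ \big(m^{2n^3}+4\rho^2\big)d\ \le\ 5m^{3n^3}d. \]
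Consider an arc with $\gamma(hf)\ne0$, and let $\theta$ be the map given by Lemma \ref{Retraction}.

The kernel of $\tau_V$ is the torsion of $H_j(F\otimes V)$. Now $H_j(M_V^N)$ is a submodule of the cokernel of $(\partial_{j+1},\phi_j)\otimes V$, so its torsion is killed by $f_2$. Hence every torsion class $\eta$ satisfies $f_0f_2\,\eta=\theta\big(f_2\,\alpha_V(\eta)\big)=0$.

As for the cokernel, \eqref{GenericImage} shows that over $k((u))$ the class of $v_l$ has the form $\alpha(\eta_l)$. Computing over this field, we get
\[ \tau_V\big(\theta(v_l)\big)\ =\ \sigma\alpha\theta\alpha(\eta_l)\ =\ f_0\,\sigma(v_l). \]
The vectors $\sigma(v_l)$ span a submodule of $G\otimes V$ that contains $f_1(G\otimes V)$. So $f_0f_1$ kills the cokernel of $\tau_V$.
\end{proof}

\subsection{Positivity on a model}

We keep the subvariety $Z$ as above. Let $\cC$ be the complex $\cdots\to\widetilde F_3\to\widetilde F_2$ on $\PP^r$, with $\widetilde F_2$ placed in degree zero. It is a resolution of the syzygy sheaf
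\[ \cK\ =\ \ker\big(\widetilde F_1\lra\OO_{\PP^r}\big). \]

\begin{proposition}\label{Positive}
Put $D=7m^{3n^3}d$. On a suitable model of $Z$, the pull-back of $\cC$ has a filtration with at most $2n$ successive quotients, each of them a $D$-positive complex.
\end{proposition}

\begin{proof}
The kernels and images of the differentials of $\widetilde F|_Z$ at the generic point define rational sections of Grassmann bundles over $Z$. Choose a normal model $Z'$ on which all of these become morphisms, and write $\cF$ for the pull-back of $\widetilde F$ to $Z'$. The cycles $\cZ_j\subseteq\cF_j$ then form a subbundle, and the boundaries $\cB_j=\cF_{j+1}/\cZ_{j+1}$ form a vector bundle. The saturation $\overline\cB_j$ of $\cB_j$ in $\cF_j$ is a subbundle of $\cZ_j$. Put $\cH_j=\cZ_j/\overline\cB_j$.

For $2\le j\le n$ consider the subcomplexes
\[ \big(\cdots\to\cF_{j+1}\to\overline\cB_j\big)\ \subseteq\ \big(\cdots\to\cF_{j+1}\to\cZ_j\big). \]
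They filter the pull-back of $\cC$. The successive quotients are
\begin{equation}\label{Pieces}
\cB_1[0],\qquad \cH_j[j-2],\qquad \big(\cB_j\to\overline\cB_j\big)[j-2]\qquad\quad(2\le j\le n),
\end{equation}
and we check that each of these is $D$-positive.

Since $Z'$ is normal, a rational map between vector bundles on $Z'$ that is not regular has a pole along some prime divisor. It then has a pole on an arc $\Spec V\to Z'$ that meets this divisor transversely at a general point, and the generic point of such an arc can be taken in any given dense open set. After trivializing $\OO(1)$ we get an arc in the previous sense. So regularity can be tested on almost all arcs. For almost all arcs the module $H_j(F\otimes V)$ has torsion submodule $(\overline\cB_j\otimes V)/(\cB_j\otimes V)$ and free quotient $\cH_j\otimes V$.

Now fix $j\ge1$, and let $G$, $\tau$ and $f$ be given by Proposition \ref{Approximation}. Put $\delta=\deg f$ and $\cG=\bigoplus\OO_{Z'}(e_i)$. By the preceding paragraph, the rational maps
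\begin{equation}\label{ThreeMaps}
\tau:\cH_j\lra\cG,\qquad f\tau^{-1}:\cG\lra\cH_j(\delta),\qquad f:\overline\cB_j\lra\cB_j(\delta)
\end{equation}
are all regular. For $j\ge2$ the first two show that $\cH_j[j-2]$ is $D$-positive. The third is a null-homotopy for multiplication by $f$ on $\cB_j\to\overline\cB_j$.

It remains to treat $\cB_1$, so we take $j=1$. We construct a form $f'$ of degree $\delta'\le2\rho^2d$, and a map $\psi:\cF_1\to\overline\cB_1(\delta')$ whose restriction to $\overline\cB_1$ is multiplication by $f'$.

Suppose first that some minimal generator $g$ of $J$ does not vanish on $Z$. Then $F$ is exact at the generic point of $Z$, so $\overline\cB_1=\cZ_1$. We take $f'=g$ and $\psi(v)=gv-\partial(v)\varepsilon$, where $\varepsilon\in F_1$ is the basis vector mapping to $g$.

Otherwise $\cZ_1=\cF_1$, and $\tau_A$ defines a homogeneous matrix $T:F_1\otimes A\to G$ of rank $\beta$. Its entries have degree at most $(\rho+1)d$, and its kernel on $Z'$ is $\overline\cB_1$. Choose $\beta$ columns forming a matrix $T'$ with $f'=\det T'\ne0$. Then $\psi=f'\cdot\mathrm{id}-\adj(T')\circ T$ has the required properties.

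In either case, the composition
\[ \cB_1\lra\cF_1\overset{\psi}{\lra}\overline\cB_1(\delta')\overset{f}{\lra}\cB_1(\delta+\delta') \]
is multiplication by $ff'$, a form of degree $\le D$. As $\cF_1$ is a sum of line bundles $\OO(e)$ with $e\ge-d$, this completes the verification for \eqref{Pieces}.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorems \ref{ThmA} and \ref{ThmC}]
By Proposition \ref{Compare}, only Theorem \ref{ThmC} remains to be proved. Let $\Sigma$ be the exceptional closed set in its statement.

Assume first that $k$ has positive characteristic. Choose a linear space $\Lambda\subseteq\PP^r$ of codimension $c$ that misses $\Sigma$. Proposition \ref{Positive} applies to every subvariety of $\Lambda$. So Theorem \ref{Criterion} gives
\[ \HH^i\big(\Lambda,\cC|_\Lambda(t)\big)=0\qquad\text{for }\ i>0\ \text{ and }\ t>t_0=14n^2m^{3n^3}d. \]
Now enlarge $\Lambda$ one dimension at a time. Suppose that the groups $\HH^i$ vanish on a hyperplane for $i>s$ and $t>t_0$. Then on the larger space, multiplication by the equation of the hyperplane is injective on $\HH^i$ for $i>s+1$ and $t>t_0$, so these groups are zero by Serre vanishing. After $c$ steps we obtain $H^i(\PP^r,\cK(t))=0$ for $i>c$ and $t>t_0$.

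For $t\ge d$ the local cohomology of $S$ and of $F_1$ vanishes in degree $t$. Therefore
\[ H^i_\fm(S/J)_t\ \cong\ H^{i+1}\big(\PP^r,\cK(t)\big)\ =\ 0\qquad\text{for }\ i\ge c\ \text{ and }\ t>t_0. \]
Since $n\ge2$ we have $m^{n^3}\ge15n^2$. So for $i\le n$ the inequality $t+i\ge m^{4n^3}d$ implies $t>t_0$, as required.

In characteristic zero, spread out $J$ and $\Sigma$ over a finitely generated subring $B\subseteq k$. By Lemma \ref{Constructible}, the set of points outside $\Sigma$ at which $\mu_x>\mu$ is constructible, and it does not meet the generic fibre. After localizing $B$, the hypotheses therefore hold on every geometric fibre. By generic freeness we may also assume that the modules $\operatorname{Ext}^j(S/J,S)$ have the same Hilbert functions on all fibres. By local duality, so do the modules $H^i_\fm(S/J)$. The result follows by passing to the geometric fibre over a closed point of $\Spec B$.
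\end{proof}

\begin{proof}[Proof of Corollary \ref{CorD}]
The sheaf $\II=\II_X$ is locally generated by at most $r$ elements. By a dimension count, $s=2r$ general elements of $J_d$ generate it everywhere. Replacing $J$ by the ideal that they span can only increase $\reg(J^a)$. So we may assume that $J$ comes from a surjection $U=\OO(-d)^{s}\to\II$.

The sheaf $\OO/\II^a$ is filtered by locally free $\OO_X$-modules of total rank $\le a^r$. It is thus Cohen--Macaulay, with multiplicities $\le a^r\mu$. Corollary \ref{CorB} gives
\[ \reg(J^a)\le Cd\quad\text{for } a\le s,\qquad\text{where }\ C=\big(s^r\mu+1\big)^{4(r+1)^3}. \]

For $a>s$ we use induction. Let $\pi$ be the blowing up of $X$, with exceptional divisor $E$. Since $X$ is a local complete intersection, $R\pi_*\OO(-bE)=\II^b$ for all $b\ge0$ \cite[VII, 3.5]{SGA6}. Pushing forward a twist of the exact Koszul complex of the surjection $\pi^*U\to\OO(-E)$, we get an exact sequence
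\[ 0\lra\Lambda^sU\otimes\II^{a-s}\lra\cdots\lra U\otimes\II^{a-1}\lra\II^a\lra0. \]
By induction all the terms preceding $\II^a$ are $(a+C)d$-regular. Hence so is $\II^a$, and the map
\[ H^0\big(U\otimes\II^{a-1}(t)\big)\lra H^0\big(\II^a(t)\big) \]
is surjective for $t\ge(a+C)d$. In this range $H^0(\II^{a-1}(t-d))=(J^{a-1})_{t-d}$, again by induction. It follows that $H^0(\II^a(t))=(J^a)_t$.
\end{proof}

\begin{example}\label{CavEx}
We close by verifying the assertions about the ideal \eqref{Cav}. Where $z\ne0$ one can eliminate $x$, and the remaining equation is $y^\mu$; the chart $w\ne0$ is symmetric. So $X$ is a local complete intersection of multiplicity $\mu$ at every point.

Modulo its last generator, $J$ becomes an ideal in the Rees algebra of $\mathfrak a=(w^{d-1},z^{d-1})\subseteq k[z,w]$. The part of $S/J$ of degree $\mu$ in $x$ and $y$ is therefore
\[ \mathfrak a^\mu\big/\big(w^{\mu(d-1)},z^{\mu(d-1)}\big), \]
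and it lies in $H^0_\fm(S/J)$. It contains the non-zero class of $(zw)^{\mu(d-1)-1}$, which corresponds to an element of degree $\mu d-2$ in $S$. Thus $\satdeg(J)\ge\mu d-1$, so the coefficient of $d$ in Theorem \ref{ThmA} must grow at least linearly with $\mu(X)$.
\end{example}

\end{document}
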